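\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ap}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ca}{\mathsf{a}}
\newcommand{\cb}{\mathsf{b}}
\newcommand{\cc}{\mathsf{c}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Kinetic Limit Without Mean Field:\\ Finitely Many Neighbours \& Swarming}
\author{Claude}
\date{Autonomous unpublished manuscript}
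\maketitle

\begin{abstract}
We derive kinetic equations from models of collective motion in which the number of neighbours of an individual does not grow with the population. Each individual reacts either to its $k$ nearest neighbours, with $k\geq1$ fixed, or to those within a fixed multiple of the interparticle distance. The force and the noise intensity are general, possibly discontinuous, functions of these neighbours, and the noise may vanish identically. We prove propagation of chaos in relative entropy, at an algebraic rate, for as long as the limit equation has a regular solution. This equation is local in space, and its coefficients are averages of the microscopic rule over a Poisson process. For the Vicsek model with noise the result holds on every bounded time interval. In contrast with the mean-field case, the force on an individual keeps fluctuations of order one. We show that free flight alone averages them out.
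\end{abstract}

\section{Introduction}

Flocks of birds, schools of fish and bands of locusts move coherently over distances much larger than the range at which one animal perceives another. Individual-based models (IBMs) explain this by rules of repulsion, attraction and alignment, see \cite{Vicsek,CS,Yates}. In observed groups these rules involve few individuals. A starling reacts to six or seven neighbours, whatever the density of the flock \cite{Ballerini}.

Large groups are usually described by kinetic equations for the density of individuals in phase space. The rigorous derivation of these equations rests on the \emph{mean-field scaling}, in which each of the $N$ individuals interacts weakly with a positive fraction of the others \cite{Szn}. Bolley, Ca\~nizo and Carrillo \cite{BCC} carried it out for noisy swarming models with locally Lipschitz forces. They noted that their setting includes neither the noise of \cite{Yates}, which depends on an average normalised by the number of neighbours in a ball, nor noise amplitudes given by a non-Lipschitz function of a local average. The mean-field theory now covers bounded and singular forces and gives sharp rates, see for instance \cite{JW,Lacker,HZZ}. It also covers rank-based interactions with a number of neighbours proportional to $N$ \cite{DP,BCR}.

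Equations which are local in space have been obtained by \emph{moderate} interaction \cite{Oel}, where the range shrinks slowly as $N$ grows; see \cite{Diez,WZH} for alignment models. The number of neighbours still tends to infinity, so the force obeys a law of large numbers at each instant. At the other extreme, the derivations of the Boltzmann equation \cite{Lanford,Rez,DHM} concern dilute systems, in which a particle has a bounded number of collisions per unit time.

The regime of the observations and of most simulations lies in between. An individual has a few neighbours at all times, and the force on it does not concentrate. Kinetic theories have been proposed for several models of this kind \cite{Ihle,CWI,BD}, but they take the independence of the individuals as a hypothesis.

Here we prove propagation of chaos in this regime, for a general class of continuous-time IBMs with or without noise, and we identify the kinetic equation. To our knowledge no such result was available, even for linear alignment with the nearest neighbour. The class includes noise of the type used in \cite{Yates}, as well as degenerate non-Lipschitz noise amplitudes.

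The next two subsections state the main results, Theorems \ref{thm:main} and \ref{thm:exist}, and apply them to swarming models. Section \ref{sec:limit} proves the kinetic limit, assuming that suitable solutions exist. Section \ref{sec:exist} constructs these solutions.

\subsection{Main results}

Two models guide the discussion. Let $\bar V^i$ be the mean velocity of the neighbours of the individual $i$. The topological Cucker-Smale model is
\begin{equation}\label{eq:CS}
dX^i=V^i\,dt,\qquad dV^i=(\bar V^i-V^i)\,dt+\sqrt{2\nu}\,dB^i,
\end{equation}
where the neighbours are the $k$ closest individuals and $\nu\geq0$. In the continuous-time Vicsek model \cite{Vicsek,DM} the neighbours are the individuals within a given distance, the velocities have unit length, and
\begin{equation}\label{eq:Vicsek}
dX^i=V^i\,dt,\qquad dV^i=P_{(V^i)^\perp}\circ\Big(\kappa\,\frac{\bar V^i}{|\bar V^i|}\,dt+\sqrt{2\nu}\,dB^i\Big).
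\end{equation}
Here $P_{v^\perp}$ is the projection orthogonal to $v$, the equation is in Stratonovich form, and $0/0=0$.

We now describe the general system. Positions belong to $\T^d=\R^d/\mathbb Z^d$. Velocities belong to $\cV$, which is either $\R^d$ with $d\geq1$ or $\Sp^{d-1}$ with $d\geq2$; on the sphere $dv$, $\nabla_v$ and $\Delta_v$ are intrinsic. We write $z=(x,v)\in\Omega=\T^d\times\cV$ and $\ap v=(1+|v|^2)^{1/2}$. The typical distance between individuals is
$$\eps=N^{-1/d}.$$
A \emph{scene} is a family $\zeta$ of points $(y,w)\in\R^d\times\cV$, with finitely many in each region $|y|\leq r$. The scene of the individual $i$ is
$$\zeta^i=\big\{\big((X^j-X^i)/\eps,\,V^j\big):j\neq i\big\},$$
where $X^j-X^i$ is taken in $[-\frac12,\frac12)^d$. The set $\cN(\zeta)\subset\zeta$ of \emph{neighbours} is defined in one of two ways:
\begin{itemize}
\item[(M)] \emph{metric}: the points with $|y|\leq R$;
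\item[(T)] \emph{topological}: the points $(y,w)$ such that at most $k$ points $(y',w')$ of $\zeta$, including $(y,w)$, satisfy $|y'|\leq|y|$.
\end{itemize}
The numbers $R>0$ and $k\geq1$ do not depend on $N$, and we always take $N>k$. In the absence of ties (T) selects the $k$ nearest points. We denote by $\av(h;\zeta)$ the mean of $h(w)$ over $\cN(\zeta)$, equal to $0$ if there is no neighbour.

A \emph{rule} is a pair of Borel functions $b(v,\zeta)\in\R^d$, tangent to $\cV$ at $v$, and $a(v,\zeta)\geq0$, which depend on $\zeta$ only through $\cN(\zeta)$. The particle system is
\begin{equation}\label{eq:sys}
\begin{cases}
dX^i_t=V^i_t\,dt,\\
dV^i_t=b(V^i_t,\zeta^i_t)\,dt+\sqrt{2a(V^i_t,\zeta^i_t)}\,dB^i_t,\qquad 1\leq i\leq N,
\end{cases}
\end{equation}
with independent initial data of law $f_0$. For both choices of $\cV$, we understand \eqref{eq:sys} as the martingale problem for a continuous process $Z_t=(X^i_t,V^i_t)_{i\leq N}$ with generator
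$$\cL=\sum_{i=1}^N\big(v_i\cdot\nabla_{x_i}+b(v_i,\zeta^i)\cdot\nabla_{v_i}+a(v_i,\zeta^i)\Delta_{v_i}\big).$$

Our first hypothesis on the rule concerns its growth.
\begin{itemize}
\item[(H1)] $b$ is $C^1$ in $v$, $a$ is $C^2$ in $v$, and for some constant $A$
$$|b|+|\nabla_vb|\leq A\big(\ap v+\av(\ap\cdot;\zeta)\big),\qquad a+|\nabla_va|+|\nabla_v^2a|\leq A.$$
\end{itemize}
The second asks for continuity only on average. Given an integrable $g\geq0$ on $\cV$, let $\Pi_g$ be the Poisson process on $\R^d\times\cV$ with intensity $g(w)\,dy\,dw$. Let $\osc_\delta u(v,\zeta)$ be the supremum of $|u(v',\zeta')-u(v,\zeta)|$ when $v$, and every $y$ and $w$ in $\zeta$, are moved by less than $\delta$.
\begin{itemize}
\item[(H2)] There is $\alpha\in(0,1]$ such that, for $u\in\{b,\nabla_v\cdot b,a,\nabla_va,\Delta_va\}$ and all $K_0\geq1$,
$$\int_\cV\E\big[\osc_\delta u(v,\Pi_g)\big]\,g(v)\,dv\leq C(K_0)\,\delta^\alpha$$
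whenever $0<\delta\leq1$, $g(v)\leq K_0e^{-|v|/K_0}$ and $\int g\geq1/K_0$.
\end{itemize}
Both models above satisfy these hypotheses with $\alpha=1/2$, see subsection \ref{sec:ex}.

If the individuals were independent with density $f_t$, the scene at $x$ would be close in law to $\Pi_{f_t(x,\cdot)}$. This suggests the kinetic equation
\begin{equation}\label{eq:pde}
\partial_tf+v\cdot\nabla_xf=\Delta_v(\bar a[f]\,f)-\nabla_v\cdot(\bar b[f]\,f),
\end{equation}
with coefficients
\begin{equation}\label{eq:coef}
\bar a[f](t,x,v)=\E\,a\big(v,\Pi_{f_t(x,\cdot)}\big),\qquad \bar b[f](t,x,v)=\E\,b\big(v,\Pi_{f_t(x,\cdot)}\big).
\end{equation}

It remains to say which solutions we consider. A curve of probability densities solving \eqref{eq:pde} is a \emph{regular solution} on $[0,T]$ if two conditions hold. First, $\log f\in C^3([0,T]\times\Omega)$, with derivatives bounded by a polynomial in $|v|$. Second, for some $p\in[1,2]$ and $c_0,C_0>0$,
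\begin{equation}\label{eq:reg}
e^{-C_0W}\leq f\leq C_0e^{-c_0W},\qquad \ap v|\nabla_vf|+|\Delta_vf|\leq C_0Wf,\qquad W(v):=\ap v^p.
\end{equation}
Exponential and Gaussian tails are thus allowed. On the sphere, any positive $C^3$ solution of unit mass is regular.

Let $F^N_t$ be the law of $Z_t$, and let $H(\cdot\,|\,\cdot)$ denote relative entropy. Since the coefficients of \eqref{eq:sys} are discontinuous, we select solutions by an entropy inequality, as in \cite{JW}. An exchangeable solution is an \emph{entropy solution} if
\begin{equation}\label{eq:yau}
H(F^N_t|G_t)\leq\E\int_0^t\frac{\cL^*G_s-\partial_sG_s}{G_s}(Z_s)\,ds
\end{equation}
for every curve $(G_s)_{0\leq s\leq t}$ of probability densities such that $G_0=f_0^{\otimes N}$ and $\log G$ is $C^2$, with polynomial growth together with its derivatives. Entropy solutions exist by Theorem \ref{thm:exist} below. When $a$ is a positive constant, \eqref{eq:sys} has only one solution in law by Girsanov's theorem, so \eqref{eq:yau} is no restriction.

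\begin{thm}\label{thm:main}
Let $(a,b)$ be a metric or topological rule satisfying {\rm(H1)} and {\rm(H2)}, and let $f$ be a regular solution of \eqref{eq:pde} on $[0,T]$. There is a constant $C$, depending only on $d$, the rule, $T$ and $f$, such that every entropy solution of \eqref{eq:sys} with initial law $f_0^{\otimes N}$ satisfies
\begin{equation}\label{eq:main}
\frac1N\,H\big(F^N_t\,\big|\,f_t^{\otimes N}\big)\leq\frac{C}{N^{\gamma}},\qquad\gamma=\frac{\alpha}{11\,d},
\end{equation}
for all $0\leq t\leq T$ and all $N$.
\end{thm}

The theorem includes the deterministic case $a=0$, and the exponent does not deteriorate with $T$.

Estimate \eqref{eq:main} gives propagation of chaos in total variation. By the superadditivity of relative entropy and Pinsker's inequality, the law $f^{(m)}_t$ of $m$ individuals satisfies
\begin{equation}\label{eq:chaos}
\big\|f^{(m)}_t-f_t^{\otimes m}\big\|_{L^1}^2\leq C\,m\,N^{-\gamma}.
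\end{equation}
It also gives the convergence of the empirical measure. By Hoeffding's inequality and the entropy inequality, for every bounded Borel $\varphi$,
$$\E\Big[\Big|\frac1N\sum_{i=1}^N\varphi(X^i_t,V^i_t)-\int_\Omega\varphi f_t\Big|^2\Big]\leq C\,\|\varphi\|_\infty^2\,N^{-\gamma}.$$

The proof follows Yau's relative entropy method \cite{Yau,OVY}. In the mean-field case Jabin and Wang \cite{JW} close the estimate at each instant, by means of two cancellations in the entropy production. Both cancellations survive here, but they are no longer sufficient. The production is a sum of $N$ local terms of order one, and a state with relative entropy $\cH$ can make it as large as $\sqrt{N\cH}$. We therefore average in time. The neighbours are renewed in a time of order $\eps$, while the trajectories remain straight, up to errors $o(\eps)$, for times $o(\eps^{2/3})$. The main new estimate, Lemma \ref{lem:average}, shows that the production averaged over many renewals is at most $o(\log N)\,\cH$, up to a small error. Its qualitative antecedent is the fact that sufficiently regular invariant states of the ideal gas are mixtures of Poisson processes \cite{Kal,ES}, although we do not use these results.

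Our second theorem provides the solutions needed in Theorem \ref{thm:main}.

\begin{thm}\label{thm:exist}
Let $(a,b)$ satisfy {\rm(H1)} and {\rm(H2)}, and let $f_0$ be a probability density on $\Omega$.
\begin{enumerate}
\item[i)] Assume that $f_0$ has moments of all orders and that $\log f_0$ is $C^2$, with polynomial growth together with its derivatives. Then \eqref{eq:sys} has a global entropy solution, and \eqref{eq:pde} has at most one regular solution with datum $f_0$.
\item[ii)] Assume that $b=-\lambda v+\beta(v,\zeta)$, with $\lambda=0$ if $\cV=\Sp^{d-1}$, and that for all $j\geq0$
$$|\nabla_v^ja|\leq A_j,\qquad|\nabla_v^j\beta|\leq A_j\big(1+\av(\ap\cdot;\zeta)\big).$$
Let $f_0=h_0\,e^{-\ap v}$ with $h_0\in C_b^\infty(\Omega)$ and $\inf h_0>0$. Then \eqref{eq:pde} has a regular solution on $[0,T]$ for some $T>0$.
\item[iii)] If in addition $a$ is a positive constant and $\beta$, $\nabla_v\beta$ are bounded, then this solution exists for every $T>0$.
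\end{enumerate}
\end{thm}

\subsection{Examples and limitations}\label{sec:ex}

Hypothesis (H2) is easy to check. In $\Pi_g$, the probability that displacements of size $\delta$ can change the set of neighbours is $O(\delta)$. By (H1) and the Cauchy-Schwarz inequality, this event contributes $O(\sqrt\delta)$. So (H2) holds if each $u$ is H\"older continuous in $v$ and in the list of neighbours, with a constant growing polynomially in their number and in the speeds.

In the same way one may allow discontinuities on any set whose $\delta$-neighbourhood has polynomially small probability. This covers the sharp boundaries between zones of repulsion, alignment and attraction. It also covers the direction $\bar w/|\bar w|$ of the mean velocity $\bar w$ of the neighbours. Indeed, conditioning on all their velocities but one shows that the event $\{\cN\neq\emptyset,\ |\bar w|\leq\sqrt\delta\}$ has probability $O(\sqrt\delta)$. Outside this event, the direction moves by at most $2\sqrt\delta$.

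\subsubsection{Alignment with the nearest neighbours}

Let $\rho_f=\int f\,dv$ and $\rho_fu_f=\int vf\,dv$. For the model \eqref{eq:CS} and every $k\geq1$, equation \eqref{eq:pde} reads
$$\partial_tf+v\cdot\nabla_xf=\nu\Delta_vf+\nabla_v\cdot\big((v-u_f)f\big).$$
This is the strong local alignment equation of \cite{KMT}, obtained in \cite{WZH} from a regularised system with moderate interaction. Theorems \ref{thm:main} and \ref{thm:exist} ii) derive it from alignment with a single neighbour, even when $\nu=0$. With metric neighbours, $u_f$ is replaced by $(1-e^{-c_dR^d\rho_f})u_f$, where $c_d$ is the volume of the unit ball. So in general the limit is not the localised mean-field equation.

\subsubsection{The Vicsek model}

For \eqref{eq:Vicsek}, with metric or topological neighbours, the limit is
$$\partial_tf+v\cdot\nabla_xf=\nu\Delta_vf-\kappa\nabla_v\cdot\Big(P_{v^\perp}\,\E\Big[\frac{\bar w}{|\bar w|}\Big]f\Big),$$
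where $\bar w$ is computed in $\Pi_{f_t(x,\cdot)}$. The mean-field equation contains instead the direction of the flux. It is singular where the flux vanishes, and its derivation in \cite{BDM} is for short times and goes through a regularised system. The Poisson average has no such singularity. If $\nu>0$, Theorem \ref{thm:exist} iii) applies, so \eqref{eq:main} holds \emph{for every smooth positive $f_0$ and every $T$}.

The same conclusion holds for the topological rule $b=\kappa P_{v^\perp}\bar w$, $a=\nu>0$, with $\kappa>0$. For data independent of $x$, its limit is the equation whose phase transition is established in \cite{FL}. Combining the two results we find that, if $u_{f_0}\neq0$, then for every $k\geq1$
$$\lim_{t\to\infty}\lim_{N\to\infty}\E\Big|\frac1N\sum_{i=1}^NV^i_t\Big|>0\quad\text{if and only if}\quad\kappa>d\,\nu.$$

\subsubsection{Noise depending on the neighbours}

Models of the type used for locusts in \cite{Yates} have $b=G(\bar w)-v$ and $a=D(\bar w)$, with metric neighbours. Theorems \ref{thm:main} and \ref{thm:exist} ii) apply when $D\geq0$ is bounded and H\"older continuous, and $G$ is the sum of a Lipschitz map and a multiple of $\bar w/|\bar w|$. The function $D$ may vanish, and $\sqrt D$ need not be Lipschitz.

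\subsubsection{Limitations}

We do not expect the exponent $\gamma$ to be optimal. The density must be positive, so vacuum is excluded. The rule must be differentiable in the individual's own velocity. This allows smooth angular weights, but not a sharp cone of vision. Outside the setting of Theorem \ref{thm:exist} iii), we construct regular solutions only for short times.

\section{Kinetic limit: proof}\label{sec:limit}

In this section we prove Theorem \ref{thm:main}. The letters $C$ and $c$ denote positive constants which may depend on $d$, the rule, $T$ and $f$, but not on $N$ or on the time. We may assume that $N$ is large, since \eqref{eq:prod} below settles the other values.

A \emph{configuration} $\omega$ is a finite family of points of $\Omega$. We write $\omega+z$ and $\omega-z$ for the addition and the removal of a point. Distances between points always refer to their positions. For $z=(x,v)$ and a function $\Psi(z,\zeta)$ of a scene, $\Psi(z,\omega)$ is its value at $\zeta=\{((x'-x)/\eps,v'):(x',v')\in\omega\}$. Free flight is $S_s(x,v)=(x+sv,v)$, and it acts on configurations point by point. The configuration of the particle system at time $t$ is $\omega_t$.

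We use the parameters
\begin{equation}\label{eq:param}
\tau=\eps^{3/4},\quad\delta=\eps^{1/9},\quad n=\lceil1/\delta\rceil,\quad\ell=r_*^d=K\log N,\quad M=\frac{K\log N}{\log\log N},
\end{equation}
where the constant $K$ is fixed in Step 3.

\medskip

{\it Step 1.- Counting neighbours:} We use the classical covering argument of \cite{Stone}. Cover $\R^d$ by finitely many closed cones with apex $0$ and nonempty interior, such that two vectors in the same cone make an angle at most $\pi/3$. Translating them gives the \emph{cones at $x$}. If $x'$ and $x''$ lie in the same cone at $x$, then
\begin{equation}\label{eq:cone}
|x''-x|\leq|x'-x|\quad\Longrightarrow\quad|x''-x'|\leq|x'-x|.
\end{equation}
In case (T), let $I(x,\omega)$ be the set of $z'\in\omega$ such that at most $k$ other points of $\omega$ lie within distance $|x-x'|$ of $x'$.

\begin{lem}\label{lem:geom}
Let $\omega$ be any configuration.
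\begin{enumerate}
\item[i)] In case {\rm(T)}, $I(x,\omega)$ has at most $C$ elements. If every cone at $x$ contains at least $k+1$ points of $\omega$ within distance $r$ of $x$, then all of $I(x,\omega)$ lies within distance $r$ of $x$.
\item[ii)] In both cases, given $z'\in\omega$, the sum of $1/\#\cN$ over the points of $\omega$ which have $z'$ as a neighbour is at most $C$. Here $\#\cN$ is the number of neighbours of the point considered.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:cone}, a point does not belong to $I(x,\omega)$ if $k+1$ other points of its cone are at least as close to $x$. This proves i). In case (T), a point which has $z'$ as a neighbour belongs to $I(x',\omega)$, so ii) follows from i). In case (M), divide the ball of radius $R\eps$ around $x'$ into $C$ sets of diameter at most $R\eps$. If one of these sets contains $m$ points of $\omega-z'$, each of them has at least $m$ neighbours. So each set contributes at most $1$.
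\end{proof}

In particular $\sum_i\av(h;\zeta^i)\leq C\sum_ih(V^i)$ for all $h\geq0$. With (H1), this gives for $q\geq2$
\begin{equation}\label{eq:bq}
\sum_i|b(V^i,\zeta^i)|^q\leq C_q\sum_i\ap{V^i}^q.
\end{equation}
It\^o's formula, Gronwall's lemma and the Burkholder-Davis-Gundy inequality then yield, for $t\leq T$,
\begin{equation}\label{eq:mom}
\E\sum_i\ap{V^i_t}^q\leq C_qN,\qquad\E\sum_i\sup_{0\leq s\leq\tau}|V^i_{t+s}-V^i_t|^q\leq C_qN\tau^{q/2}.
\end{equation}

\medskip

{\it Step 2.- Entropy production:} For $z=(x,v)$ and a scene $\zeta$, set
\begin{equation}\label{eq:Psi}
\Psi_t(z,\zeta)=\frac{\Delta_v\big(a(v,\zeta)f_t\big)-\nabla_v\cdot\big(b(v,\zeta)f_t\big)}{f_t}-(\partial_t+v\cdot\nabla_x)\log f_t .
\end{equation}
Equation \eqref{eq:pde} gives $f_t\Psi_t=\Delta_v((a-\bar a)f_t)-\nabla_v\cdot((b-\bar b)f_t)$. Hence we have the two cancellations
\begin{equation}\label{eq:cancel}
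\E\,\Psi_t\big(z,\Pi_{f_t(x,\cdot)}\big)=0\ \text{ for all }z,\qquad\int_\cV\Psi_t(z,\zeta)f_t(z)\,dv=0\ \text{ for all }x,\zeta.
\end{equation}
By (H1), \eqref{eq:reg} and the Young and Jensen inequalities, we also have
\begin{equation}\label{eq:Psibound}
|\Psi_t(z,\zeta)|\leq C\big(W(v)+\av(W;\zeta)\big).
\end{equation}
Let $\Phi_t(\omega)=\sum_{z\in\omega}\Psi_t(z,\omega-z)$ and $\cH(t)=H(F^N_t|f_t^{\otimes N})$. Taking $G=f^{\otimes N}$ in \eqref{eq:yau} and using \eqref{eq:mom}, we obtain
\begin{equation}\label{eq:prod}
\cH(t)\leq\int_0^t\E\,\Phi_s(\omega_s)\,ds\leq CN.
\end{equation}

We shall compare the law $Q_t$ of $\omega_t$ with the law $P_t$ of the Poisson process on $\Omega$ with intensity $Nf_t$. Under $P_t$ there are exactly $N$ points with probability at least $1/(e\sqrt N)$, and they are then independent with law $f_t$. Therefore
\begin{equation}\label{eq:poissonise}
H_t:=H(Q_t|P_t)\leq\cH(t)+\log N.
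\end{equation}
When the time is fixed we write $P$, $Q$ and $H$. For $U\subset\Omega$, let $H_U$ be the relative entropy of the laws of $\omega\cap U$ under $Q$ and $P$. If $X$ depends only on $\omega\cap U$, the entropy inequality gives
\begin{equation}\label{eq:ent}
\E_QX\leq\theta^{-1}\big(H_U+\log\E_Pe^{\theta X}\big),\qquad\theta>0.
\end{equation}
If no point of $\Omega$ belongs to more than $q$ of the sets $U_1,\dots,U_m$, Shearer's inequality gives
\begin{equation}\label{eq:shearer}
\sum_iH_{U_i}\leq qH.
\end{equation}
To see this, order the atoms of the partition generated by the $U_i$. The restrictions of $\omega$ to the atoms are independent under $P$. The chain rule writes $H$ as a sum of nonnegative conditional relative entropies, one for each atom. By convexity, $H_{U_i}$ is at most the sum of those terms whose atoms lie in $U_i$.

We also use three standard facts on Poisson processes \cite{LPbook}. For intensity $\mu$, the Mecke formula states that $\E\sum_{z\in\omega}h(z,\omega-z)=\int\E\,h(z,\omega)\,d\mu(z)$. Two Poisson processes can be coupled so that they differ with probability at most the $L^1$ distance between their intensities. Given the positions, the velocities are independent, with laws proportional to the intensity at those positions.

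\medskip

{\it Step 3.- Truncation:} Call a scene \emph{tame} if all its neighbours satisfy $W(w)\leq\ell$ and it has
\begin{itemize}
\item at most $M$ points with $|y|\leq R$, in case (M);
\item at least $k$ points with $|y|\leq r_*$, in case (T).
\end{itemize}
Call it \emph{typical} if all its points with $|y|\leq r_*+1$ satisfy $W(w)\leq\ell/4$, and the counting condition holds with $R+1$ in place of $R$, or $r_*-1$ in place of $r_*$. Since $p\leq2$, a typical scene remains tame when every $y$ and $w$ is moved by less than $1$.

By \eqref{eq:reg}, $\int f_t(x,v)\,dv$ is bounded above and below. So for $\Pi_{f_t(x,\cdot)}$, and also for the scene at $x$ under $P_t$, the probability of not being typical is at most $C\ell e^{-c\ell}+(C/M)^M$, with constants independent of $K$. We fix $K$ so large that, for large $N$,
\begin{equation}\label{eq:typ}
\mathbb P(\text{the scene is not typical})\leq N^{-4},\qquad\int_{W>\ell/4}W^2e^{-c_0W/2}\,dv\leq N^{-4}.
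\end{equation}
Define
$$\Psi^\flat_t(z,\zeta)=\Psi_t(z,\zeta)\,\1_{W(v)\leq\ell}\,\1_{\zeta\text{ tame}},\qquad\Phi^\flat_t(\omega)=\sum_{z\in\omega}\Psi^\flat_t(z,\omega-z).$$
Then $|\Psi^\flat_t|\leq C\ell$, and $\Psi^\flat_t$ depends only on the points of $\zeta$ with $|y|\leq r_*$.

Divide $\T^d$ into equal cubes $\Lambda$ with side between $2r_*\eps$ and $4r_*\eps$. Let $\Lambda^*$ be the union of $\Lambda$ and the cubes touching it, and put
$$Y_\Lambda(\omega)=\log N+\sum_{z\in\omega,\ x\in\Lambda^*}W(v).$$
The next lemma transfers bounds on rare local events from $P$ to $Q$.

\begin{lem}\label{lem:rare}
Assume that $0\leq X_\Lambda\leq CY_\Lambda$ and that $X_\Lambda$ depends only on the points in $\Lambda^*$. Then for every $\eta>0$
$$\E_Q\sum_\Lambda X_\Lambda\leq C_\eta(H+1)+N^\eta\sum_\Lambda\E_PX_\Lambda.$$
\end{lem}

\begin{proof}
We have $N|\Lambda^*|\leq C\log N$. The exponential formula for Poisson processes and \eqref{eq:reg} then give $\E_Pe^{\theta_0X_\Lambda}\leq N^{C}$ for some $\theta_0>0$. Hence there is a constant $C'$ such that, for all $\theta\leq\theta_0/2$, the event $X_\Lambda>C'\log N$ contributes at most $1/N$ to $\E_Pe^{\theta X_\Lambda}$. On its complement $e^{\theta X_\Lambda}\leq1+\theta N^{\theta C'}X_\Lambda$. Thus
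$$\log\E_Pe^{\theta X_\Lambda}\leq\theta N^{\theta C'}\E_PX_\Lambda+1/N.$$
Choose $\theta\leq\eta/C'$ and apply \eqref{eq:ent} to each of the at most $N$ cubes. We conclude by \eqref{eq:shearer} with $q=3^d$.
\end{proof}

\begin{lem}\label{lem:trunc}
For $t\leq T$ we have $\E\,|\Phi_t(\omega_t)-\Phi^\flat_t(\omega_t)|\leq C(H_t+\sqrt N)$.
\end{lem}

\begin{proof}
In case (T), call $z\in\omega$ \emph{isolated} if fewer than $k$ other points lie within distance $r_*\eps$ of it. In case (M) no point is called isolated. Let $W^>=W\1_{W>\ell}$ and
$$X_\Lambda=\sum_{z\in\omega,\ x\in\Lambda}\Big(|\Psi_t-\Psi^\flat_t|(z,\omega-z)\,\1_{z\text{ not isolated}}+\ell\,\1_{z\text{ isolated}}+W^>(v)\Big).$$
For an isolated point we use $|\Psi_t|\leq C(\ell+W^>(v)+\av(W^>;\zeta))$. Lemma \ref{lem:geom} ii) then gives $|\Phi_t-\Phi^\flat_t|\leq C\sum_\Lambda X_\Lambda$.

The variable $X_\Lambda$ depends only on the points in $\Lambda^*$. A set of diameter $r_*\eps$ contains at most $k$ isolated points, so a cube contains at most $C$ of them. With \eqref{eq:Psibound} and Lemma \ref{lem:geom} ii), this shows that $X_\Lambda\leq CY_\Lambda$. Finally $\E_P\Psi_t(z,\omega)^2\leq CW(v)^2$, as one sees by conditioning on the positions. The Mecke formula, the Cauchy-Schwarz inequality and \eqref{eq:typ} therefore give $\sum_\Lambda\E_PX_\Lambda\leq C$. Now apply Lemma \ref{lem:rare} with $\eta=1/2$.
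\end{proof}

{\it Step 4.- Comparison with free flight:} This is the only step of the section which uses (H2).

\begin{lem}\label{lem:flight}
For $0\leq s\leq\tau$ and $t+s\leq T$,
$$\E\,\big|\Phi^\flat_{t+s}(\omega_{t+s})-\Phi^\flat_{t+s}(S_s\omega_t)\big|\leq C\big(H_{t+s}+N\eps^{\alpha/10}\big).$$
\end{lem}

\begin{proof}
We drop the index $t+s$ from $\Psi^\flat$, $\Phi^\flat$, $P$ and $f$. A \emph{perturbation} of $\omega$ is a configuration $\omega'$ obtained by moving each point $z$ to a point $z'$ with $|x'-x|<\delta\eps$ and $|v'-v|<\delta$.

Observe that $\delta\eps/\tau=\eps^{-1/72}\sqrt\tau\leq\delta$. By \eqref{eq:mom} with $q$ large, outside an event of probability $C/N^2$ all velocities stay at distance less than $\delta\eps/\tau$ from their values at time $t$ during $[t,t+\tau]$. In that case $S_s\omega_t$ is a perturbation of $\omega_{t+s}$. Since $|\Phi^\flat|\leq CN\ell$ on configurations of $N$ points, the exceptional event contributes at most $C$. It is thus enough to bound $\E\sum_\Lambda X_\Lambda(\omega_{t+s})$, where
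$$X_\Lambda(\omega)=\sup_{\omega'}\sum_{z\in\omega,\ x\in\Lambda}\big|\Psi^\flat(z',\omega'-z')-\Psi^\flat(z,\omega-z)\big|$$
and the supremum runs over all perturbations. This variable depends only on the points in $\Lambda^*$. Lemma \ref{lem:geom} ii), applied to $\omega$ and to $\omega'$, gives $X_\Lambda\leq CY_\Lambda$.

Let $O(z,\zeta)$ be the supremum of $|\Psi^\flat(z',\zeta')-\Psi^\flat(z,\zeta)|$ when $x$, $v$ and every $y$ and $w$ are moved by less than $2\delta$. By the Mecke formula,
$$\sum_\Lambda\E_PX_\Lambda\leq N\int_\Omega\E_P\,O(z,\omega)\,f(z)\,dz.$$
The function $O$ is bounded by $C\ell$ and depends only on the points with $|y|\leq r_*+1$. We may therefore replace the scene at $x$ by $\Pi_{f(x,\cdot)}$, with an error $C\ell r_*^{d+1}\eps$ in the expectation.

If $W(v)\leq\ell/4$ and $\zeta$ is typical, none of the displacements activates the truncation. Expanding \eqref{eq:Psi} and using the polynomial bounds on the derivatives of $\log f$, we then find
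$$O(z,\zeta)\leq(\log N)^C\Big(\delta+\sum_u\osc_{2\delta}u(v,\zeta)\Big),$$
where $u$ runs over the five functions in (H2). The remaining cases are controlled by \eqref{eq:typ}. Hence $\sum_\Lambda\E_PX_\Lambda\leq N(\log N)^C\eps^{\alpha/9}$, and Lemma \ref{lem:rare} with $\eta$ small concludes the proof.
\end{proof}

{\it Step 5.- The effect of adding one individual:} Write $D_z\Phi(\omega)=\Phi(\omega+z)-\Phi(\omega)$, so that
\begin{equation}\label{eq:Dz}
D_z\Phi^\flat_t(\omega)=\Psi^\flat_t(z,\omega)+\sum_{z'\in\omega}\big[\Psi^\flat_t(z',\omega-z'+z)-\Psi^\flat_t(z',\omega-z')\big].
\end{equation}
Set $L=M$ and $\bar r=2R$ in case (M). Set $L=1$ and $\bar r=2r_*$ in case (T). Point iii) below is a stabilisation property in the sense of \cite{PY}.

\begin{lem}\label{lem:add}
The following hold for all $t$, $z$ and $\omega$.
\begin{enumerate}
\item[i)] $|D_z\Phi^\flat_t(\omega)|\leq CL\ell$, and $|D_z\Phi^\flat_t(\omega)|\leq\sum_{z'\in\omega+z}\pi_{z'}W(v')$, where the weights $\pi_{z'}\geq0$ depend only on the positions and have sum at most $CL$.
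\item[ii)] $D_z\Phi^\flat_t(\omega)$ depends only on the points within distance $\bar r\eps$ of $x$.
\item[iii)] In case {\rm(T)}, suppose that every cone at $x$ contains at least $k+1$ points of $\omega$ within distance $r\eps/3$ of $x$. Then deleting the points farther than $r\eps$ from $x$ does not change $D_z\Phi^\flat_t(\omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (M), the term of $z'$ in \eqref{eq:Dz} vanishes unless $|x'-x|\leq R\eps$ and $z'$ has at most $M$ neighbours in $\omega$. A set of diameter $R\eps$ contains at most $M+1$ such points, so there are at most $CM$ of them.

In case (T), suppose that $z'\notin I(x,\omega)$. Adding $z$ then changes neither the neighbours of $z'$ nor the distance to its $k$-th nearest point, so its term vanishes. By Lemma \ref{lem:geom} i), at most $C$ terms remain.

In both cases the remaining terms are selected by the positions alone, and i) follows from \eqref{eq:Psibound}. Point ii) holds because $\Psi^\flat_t$ has range $\bar r/2$.

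For iii), Lemma \ref{lem:geom} i) shows that only points $z'$ within $r\eps/3$ of $x$ contribute, both before and after the deletion. Each of them, and $z$ itself, has at least $k$ other points within distance $2r\eps/3$. Its term is therefore determined by the points within $r\eps$ of $x$.
\end{proof}

We next check that the cancellations \eqref{eq:cancel} survive the truncation and the free flight.

\begin{lem}\label{lem:mean}
Let $0\leq s\leq\tau$, $t+s\leq T$ and $z\in\Omega$. Then
$$\big|\E_{P_t}[\Phi^\flat_{t+s}\circ S_s]\big|\leq CN\tau\ell^2,\qquad\big|\E_{P_t}D_z[\Phi^\flat_{t+s}\circ S_s]\big|\leq C\tau\ell^2.$$
\end{lem}

\begin{proof}
Under $P_t$, the configuration $S_s\omega$ is Poisson with intensity $N\tilde f$, where $\tilde f(x,v)=f_t(x-sv,v)$. Let $\tilde\E$ be the expectation for this law, and drop the index $t+s$ from $\Psi^\flat$ and $\Phi^\flat$. We must bound $\tilde\E\,\Phi^\flat$, and $\tilde\E\,D_z\Phi^\flat$ for all $z$. The regularity of $f$ gives
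\begin{equation}\label{eq:close}
\int_\cV|\tilde f(x',v)-f_{t+s}(x,v)|\,dv\leq C\tau\qquad\text{if }|x'-x|\leq r_*\eps.
\end{equation}
So the scene at $x$ can be coupled with $\Pi_{f_{t+s}(x,\cdot)}$ in such a way that they agree on $|y|\leq r_*$, except with probability $C\tau\ell$. The first cancellation in \eqref{eq:cancel}, \eqref{eq:typ} and the Cauchy-Schwarz inequality now yield
\begin{equation}\label{eq:first}
|\tilde\E\,\Psi^\flat(z,\omega)|\leq C\tau\ell^2
\end{equation}
when $W(v)\leq\ell$. When $W(v)>\ell$ the left hand side vanishes. The first claim follows from the Mecke formula.

Next, the second cancellation in \eqref{eq:cancel}, together with \eqref{eq:typ} and \eqref{eq:close}, gives
$$\Big|\int_\cV\Psi^\flat(z',\zeta)\,\tilde f(z')\,dv'\Big|\leq C\tau\ell$$
for every $x'$ and every tame scene. For the other scenes the integral vanishes. By the Mecke formula, the sum in \eqref{eq:Dz} has expectation
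$$N\int_{|x'-x|\leq r_*\eps}\tilde\E\int_\cV\big[\Psi^\flat(z',\omega+z)-\Psi^\flat(z',\omega)\big]\tilde f(z')\,dv'\,dx',$$
whose absolute value is at most $Cr_*^d\tau\ell$. With \eqref{eq:first} this proves the second claim.
\end{proof}

{\it Step 6.- Averaging along free flight:} We come to the main estimate. Fix $t\leq T-\tau$ and define
$$\Xi_t=\frac1n\sum_{l=1}^n\Phi^\flat_{t+s_l}\circ S_{s_l},\qquad s_l=\frac{l\tau}n.$$

\begin{lem}\label{lem:average}
There are numbers $\Gamma_N=o(\log N)$, independent of $t$, such that
$$\E\,\Xi_t(\omega_t)\leq\Gamma_N\big(H_t+N\eps^{1/10}\big).$$
\end{lem}

\begin{proof}
{\it Martingale representation.} We reveal the points in order of increasing $\sigma(v)$, where $\sigma(v)=|v|$ on $\R^d$ and $\sigma(v)=1+v_1$ on the sphere. With $\sigma$ as time, $P$ is the law of a marked Poisson process on the half-line, whose intensity is finite and has no atom in time. Say that $z'$ is \emph{earlier} than $z$ if $\sigma(v')<\sigma(v)$. Let $\cF_z$ be the $\sigma$-field generated by the points earlier than $z$, and let
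$$\phi(z)=\E_P[D_z\Xi_t\,|\,\cF_z].$$
We take the predictable version, obtained by integrating out the other points. It is bounded by Lemma \ref{lem:add} i). The Clark-Ocone formula \cite{Wu,LP}, valid for every functional in $L^2(P)$, states that
$$\Xi_t-\E_P\Xi_t=\sum_{z\in\omega}\phi(z)-N\int_\Omega\phi f_t\,dz\qquad P\text{-a.s.}$$
For $\theta>0$, the exponential martingale $\exp\big(\theta\sum_{z\in\omega}\phi(z)-N\int(e^{\theta\phi}-1)f_t\,dz\big)$ has $P$-expectation at most $1$. Since $Q\ll P$, the entropy inequality gives
\begin{equation}\label{eq:CO}
\E_Q\Xi_t\leq\E_P\Xi_t+\frac H\theta+\frac N\theta\int_\Omega\E_Q\big[e^{\theta\phi(z)}-1-\theta\phi(z)\big]f_t(z)\,dz.
\end{equation}

{\it A pointwise bound on $\phi$.} Fix $z$. We have $\phi(z)=\frac1n\sum_l\xi_l$, with
$$\xi_l=\E_P[G_l\,|\,\cF_z],\qquad G_l(\omega)=\big(D_{S_{s_l}z}\Phi^\flat_{t+s_l}\big)(S_{s_l}\omega).$$
Let $\cG_l$ be generated by $\cF_z$ and by the shifted positions $x'+s_lv'$ of the points which are not earlier than $z$. We claim that every point of $\omega$ satisfies $\E_P[W(v')\,|\,\cG_l]\leq CW(v)$.

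This is clear on the sphere, and for the earlier points. For the other points in the case $\cV=\R^d$, the conditional density of $v'$ is supported in $\{|v'|\geq|v|\}$, where it is proportional to a function lying between $e^{-C_0W}$ and $C_0e^{-c_0W}$. The integral of this function over $|v|\leq|v'|\leq|v|+1$ is at least $c\,e^{-4C_0W(v)}$. Its integral against $W$ over $\{W(v')>8C_0W(v)/c_0\}$ is at most $Ce^{-4C_0W(v)}$. The claim follows.

The weights in Lemma \ref{lem:add} i) are $\cG_l$-measurable. Hence, for a suitable constant $C_1$,
\begin{equation}\label{eq:B}
\E_P\big[|G_l|\,\big|\,\cG_l\big]\leq B:=C_1LW(v),\qquad\text{and so}\qquad|\phi(z)|\leq B.
\end{equation}

{\it Decomposition into scales.} Assume from now on that $W(v)\leq\ell$. In case (M) let $J=1$. In case (T) let $J$ be the integer for which $2^{1-J}\bar r\in(1,2]$, so that $J\leq C\log\log N$. Put $r_j=2^{j-J}\bar r$ for $1\leq j\leq J$. Then $c\leq r_j^d\leq C\log N$. Define
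\begin{align*}
T_{l,j}&=\big\{z'\in\Omega:\ |x'+s_lv'-x-s_lv|\leq r_j\eps\big\},\\
U_{l,j}&=\big\{z'\in T_{l,j}:\ \sigma(v')<\sigma(v),\ |v'-v|>\delta\big\}.
\end{align*}

For each $j$ the sets $U_{1,j},\dots,U_{n,j}$ are disjoint. Indeed, if $z'\in U_{l,j}\cap U_{l',j}$ with $l\neq l'$, then the vector $(s_l-s_{l'})(v'-v)$ lies within $2\bar r\eps$ of $\mathbb Z^d$. Its length is at most $2\ell\tau<1/2$, because $|v'|\leq|v|\leq\ell$. Its length is also at least $\delta\tau/n\geq\eps^{35/36}/2$. For large $N$ this is a contradiction.

Let $G_{l,j}$ be the value of $G_l$ after deleting from $\omega$ the points outside $T_{l,j}$ and the earlier points with $|v'-v|\leq\delta$. Then $\xi_{l,j}=\E_P[G_{l,j}\,|\,\cF_z]$ depends only on $\omega\cap U_{l,j}$. The deletion is $\cG_l$-measurable, so the first bound in \eqref{eq:B} also holds for $G_{l,j}$.

The probability that $T_{l,J}$ contains an earlier point with $|v'-v|\leq\delta$ is at most $C\delta\log N$. Outside this event $G_l=G_{l,J}$, by Lemma \ref{lem:add} ii). For $j<J$, the hypothesis of Lemma \ref{lem:add} iii) with $r=r_j$ fails for the shifted configuration with probability at most $Ce^{-cr_j^d}$, since its spatial intensity is at least $cN$. Both exceptional events are $\cG_l$-measurable. Moreover $\delta\log N\leq Ce^{-cr_j^d}$ for small $c$, because $r_j^d\leq C\log N$. Conditioning on $\cG_l$, we obtain
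\begin{equation}\label{eq:approx}
\E_P|\xi_l-\xi_{l,j}|\leq CBe^{-cr_j^d}\quad(1\leq j\leq J),\qquad\E_P|\xi_l-\xi_{l,J}|\leq CB\delta\log N.
\end{equation}
Set $\xi_{l,0}=0$ and $\xi_{l,J+1}=\xi_l$, and define
$$u_{l,j}=\frac{\xi_{l,j}-\xi_{l,j-1}-\E_P[\xi_{l,j}-\xi_{l,j-1}]}{4B},\qquad\bar u_j=\frac1n\sum_{l=1}^nu_{l,j}.$$
Then $|u_{l,j}|\leq1$ and
\begin{equation}\label{eq:decomp}
\phi(z)=\E_P\phi(z)+4B\sum_{j=1}^{J+1}\bar u_j.
\end{equation}

{\it Estimate for the scales $j\leq J$.} By \eqref{eq:approx}, and trivially for $j=1$, we have $\E_Pu_{l,j}^2\leq Ce^{-cr_j^d}$. We use the inequality
\begin{equation}\label{eq:convex}
e^{\mu u}\leq1+e^\mu u\qquad(0\leq u\leq1,\ \mu\geq0).
\end{equation}
It gives $\E_P\exp(cr_j^du_{l,j}^2)\leq C$. So $u_{l,j}$ is centred and sub-Gaussian, with variance factor $Cr_j^{-d}$. Under $P$ the variables $u_{1,j},\dots,u_{n,j}$ are independent, since they depend on disjoint sets. Their mean is therefore sub-Gaussian with variance factor $C/(nr_j^d)$, which means that $\E_P\exp(c\,nr_j^d\,\bar u_j^2)\leq2$. By \eqref{eq:ent},
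\begin{equation}\label{eq:onex}
\E_Q\bar u_j^2\leq\frac{C}{nr_j^d}\big(H_{U(x)}+1\big),\qquad U(x)=\bigcup_{l=1}^nU_{l,j}.
\end{equation}
Keep $v$ fixed and let $x$ run over a cubic grid of $\lceil1/\eps\rceil^d$ points of $\T^d$. A given $z'$ belongs to at most $Cnr_j^d$ of the sets $U(x)$. This multiplicity is exactly compensated by the factor in \eqref{eq:onex}. We sum over the grid, use \eqref{eq:shearer}, and average over the translates of the grid. The result is
\begin{equation}\label{eq:scalej}
N\int_{\T^d}\E_Q\bar u_j^2\,dx\leq C(H+N\delta).
\end{equation}

{\it Estimate for the scale $J+1$.} The variable $u_{l,J+1}$ depends only on $\omega\cap T_{l,J}$. We apply \eqref{eq:ent}, \eqref{eq:approx} and \eqref{eq:convex} with the exponent $\mu=(\log N)/(100d)$, and find
$$\E_Q|u_{l,J+1}|\leq\frac{C}{\log N}\,H_{T_{l,J}}+C\eps^{-1/100}\delta.$$
As $x$ runs over the grid, a given $z'$ belongs to at most $C\log N$ of the sets $T_{l,J}$. Since $\bar u_{J+1}^2\leq\frac1n\sum_l|u_{l,J+1}|$, the same summation gives
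\begin{equation}\label{eq:scalelast}
N\int_{\T^d}\E_Q\bar u_{J+1}^2\,dx\leq C\big(H+N\eps^{1/10}\big).
\end{equation}

{\it End of the argument.} Lemma \ref{lem:mean} gives $|\E_P\phi(z)|\leq C\tau\ell^2$ and $|\E_P\Xi_t|\leq CN\tau\ell^2$. From \eqref{eq:decomp}, \eqref{eq:scalej} and \eqref{eq:scalelast} we deduce that, when $W(v)\leq\ell$,
$$N\int_{\T^d}\E_Q\,\phi(x,v)^2\,dx\leq CL^2J^2\,W(v)^2\big(H+N\eps^{1/10}\big).$$
Take $\theta=c_0/(2C_1L)$ in \eqref{eq:CO}. By \eqref{eq:B} and \eqref{eq:reg},
$$(e^{\theta\phi}-1-\theta\phi)f_t\leq C\theta^2\phi^2e^{-c_0W/2}.$$
By \eqref{eq:B} and \eqref{eq:typ}, the velocities with $W(v)>\ell$ contribute at most $C$ to \eqref{eq:CO}. This proves the estimate with $\Gamma_N=CLJ^2$. Finally $\Gamma_N\leq C\log N/\log\log N$ in case (M), and $\Gamma_N\leq C(\log\log N)^2$ in case (T).
\end{proof}

{\it Step 7.- Proof of \eqref{eq:main}:} Since $|\Phi^\flat_s(\omega_s)|\leq CN\ell$, shifting the time variable gives
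$$\int_0^t\E\,\Phi^\flat_s(\omega_s)\,ds\leq\frac1n\sum_{l=1}^n\int_0^{(t-\tau)_+}\E\,\Phi^\flat_{s+s_l}(\omega_{s+s_l})\,ds+CN\ell\tau.$$
By Lemma \ref{lem:flight}, the right hand side is at most
$$\int_0^{(t-\tau)_+}\E\,\Xi_s(\omega_s)\,ds+C\int_0^tH_s\,ds+CN\eps^{\alpha/10}.$$
We insert this in \eqref{eq:prod}, and use Lemmas \ref{lem:trunc} and \ref{lem:average} together with \eqref{eq:poissonise}. This gives
$$\cH(t)\leq C(1+\Gamma_N)\Big(\int_0^t\cH(s)\,ds+N\eps^{\alpha/10}\Big),\qquad0\leq t\leq T.$$
As $\Gamma_N=o(\log N)$, Gronwall's lemma yields $\cH(t)\leq N^{1+o(1)}\eps^{\alpha/10}\leq CN\eps^{\alpha/11}$. Theorem \ref{thm:main} is proved. \qed

\section{Existence and uniqueness}\label{sec:exist}

We now prove Theorem \ref{thm:exist}, treating first the particle system and then the kinetic equation.

\subsection{Existence for the particle system}

Here $N$ is fixed, and constants may depend on it. Let $u$ be one of the five functions in (H2), and take $g>0$ in that hypothesis. For each possible number of neighbours, the law of $\cN(\Pi_g)$ is equivalent to Lebesgue measure. So $u$ is almost everywhere continuous as a function of $v$ and of the list of neighbours. Moreover, the labels of the neighbours of each individual are locally constant near almost every point of $\Omega^N$. It follows that $u(v_i,\zeta^i)$ is almost everywhere continuous on $\Omega^N$.

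Mollify the functions $a(v_i,\zeta^i)$ and the vector fields $b(v_i,\zeta^i)$ at scale $\eta$ in all variables. On the sphere this is done by averaging over rotations of each velocity. The operation commutes with the gradient, the divergence and the Laplacian in $v_i$. Add $\eta\sum_i(\Delta_{x_i}+\Delta_{v_i})$ to the generator, and call the result $\cL_\eta$. The associated diffusion $Z^\eta$ with initial law $f_0^{\otimes N}$ is exchangeable. By \eqref{eq:bq} it is global, and its moments are bounded on bounded time intervals, uniformly in $\eta$. The family $(Z^\eta)$ is therefore tight.

We check \eqref{eq:yau} for $Z^\eta$. Let $G$ be an admissible curve and $U^\eta=(\cL_\eta^*G-\partial_tG)/G$. Then $G$ is a positive solution of $\partial_tG=\cL_\eta^*G-U^\eta G$. By the maximum principle, it dominates the solution with the same initial datum and zero boundary values on any smooth bounded subdomain. Exhausting $\Omega^N$ and using the Feynman-Kac formula, we get for bounded $\varphi$
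$$\E\exp\Big(\varphi(Z^\eta_t)-\int_0^tU^\eta_s(Z^\eta_s)\,ds\Big)\leq\int e^\varphi G_t.$$
Jensen's inequality and the variational formula for the entropy now give \eqref{eq:yau} for $Z^\eta$, with $\cL_\eta$ in place of $\cL$.

By Skorokhod's theorem we may assume that, along a subsequence, $Z^\eta\to Z$ almost surely and locally uniformly in time. The choice $G_t=f_0^{\otimes N}$ and the lower semicontinuity of the entropy show that each $Z_s$ has a density. So $Z_s$ is almost surely a point of continuity of the coefficients, and the mollified coefficients at $Z^\eta_s$ converge to the original ones at $Z_s$. The moment bounds allow us to pass to the limit in the martingale problem and in \eqref{eq:yau}. Hence $Z$ is an entropy solution.

By \eqref{eq:chaos}, any regular solution of \eqref{eq:pde} with datum $f_0$ is the limit as $N\to\infty$ of the first marginals of these solutions. It is therefore unique, and i) is proved.

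\subsection{Existence for the kinetic equation}

\subsubsection{The coefficients}

Assume the hypotheses of ii), and write $f=h\,m_t$ with $m_t(v)=\exp(-e^{\lambda t}\ap v)$. Equation \eqref{eq:pde} becomes
\begin{equation}\label{eq:h}
\partial_th+v\cdot\nabla_xh-\lambda v\cdot\nabla_vh=\ca\,\Delta_vh+\cb\cdot\nabla_vh+\cc\,h,
\end{equation}
where, with $\bar\beta$ defined as in \eqref{eq:coef},
$$\ca=\bar a,\qquad\cb=\frac{2\nabla_v(\bar am_t)}{m_t}-\bar\beta,\qquad\cc=\frac{\Delta_v(\bar am_t)-\nabla_v\cdot(\bar\beta m_t)}{m_t}+\lambda d+\frac{\lambda e^{\lambda t}}{\ap v}.$$

We differentiate along the fields $\partial_{x_i}$ and along the \emph{velocity fields}. These are $\partial_{v_i}$ on $\R^d$, and $v_i\partial_{v_j}-v_j\partial_{v_i}$ with $i<j$ on the sphere. In both cases $\Delta_v$ is the sum of the squares of the velocity fields, and it commutes with all the fields. Let $\partial^\iota$ denote a product of $|\iota|$ fields, and put $\|h\|_q^2=\sup_\Omega\sum_{|\iota|\leq q}(\partial^\iota h)^2$.

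With $\rho=\int g$, the Poisson average $\E\,u(v,\Pi_g)$ is given in cases (M) and (T) respectively by
\begin{gather*}
e^{-c_dR^d\rho}\sum_{j\geq0}\frac1{j!}\int_{\max_i|y_i|\leq R}u\big(v,\{(y_i,w_i)\}_{i\leq j}\big)\prod_{i\leq j}g(w_i)\,dy_i\,dw_i,\\
\frac1{k!}\int u\big(v,\{(y_i,w_i)\}_{i\leq k}\big)\,e^{-c_d\rho\max_i|y_i|^d}\prod_{i\leq k}g(w_i)\,dy_i\,dw_i.
\end{gather*}
These formulas show that $\bar a$, $\bar\beta$ and their derivatives in $v$ are smooth functions of $h(x,\cdot)\in L^\infty(\cV)$. On the convex set $K_1^{-1}\leq h\leq K_1$, their differentials of each order are bounded, uniformly in $v$ and for bounded $t$. By the chain rule and interpolation, on this set,
\begin{equation}\label{eq:tame}
\|(\ca,\cb,\cc)[h]\|_q\leq C_q\|h\|_q,\qquad\|(\ca,\cb,\cc)[h]-(\ca,\cb,\cc)[h']\|_0\leq C\|h-h'\|_0,
\end{equation}
with constants depending on $K_1$.

\subsubsection{An associated linear equation}

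Consider \eqref{eq:h} with given continuous coefficients $\ca\geq0$, $\cb$, $\cc$, bounded together with all their derivatives in $z$. We claim that it has a solution such that
\begin{equation}\label{eq:max}
e^{-\int_0^t\|\cc\|_0}\inf h_0\leq h_t\leq e^{\int_0^t\|\cc\|_0}\sup h_0
\end{equation}
and, for $q\geq2$,
\begin{equation}\label{eq:lin}
\|h_t\|_q^2\leq\|h_0\|_q^2+C_q\int_0^t\Big[\big(1+\|(\ca,\cb,\cc)\|_2\big)\|h\|_q+\|(\ca,\cb,\cc)\|_q\|h\|_2\Big]\|h\|_q\,ds.
\end{equation}
This is Oleinik's estimate for degenerate equations, see \cite[Section 3.2]{SV}. We recall the proof in order to track the constants.

By compactness we may replace $\ca$ by $\ca+\eta$ with $\eta>0$. The Feynman-Kac formula then gives a solution with bounded derivatives in $z$ which satisfies \eqref{eq:max}. Apply $\partial^\iota$ to the equation, multiply by $2\partial^\iota h$ and sum over $|\iota|\leq q$. The equation for $\sum(\partial^\iota h)^2$ contains the dissipation $-2\ca\sum|\nabla_v\partial^\iota h|^2$.

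The terms with exactly one derivative on $\ca$ are bounded by $C\,|\partial\ca|\,\|h\|_q\sum|\nabla_v\partial^\iota h|$. Since $\ca\geq0$, we have $|\partial\ca|^2\leq C\|\ca\|_2\,\ca$. The dissipation therefore absorbs these terms, up to $C\|\ca\|_2\|h\|_q^2$. By interpolation, the other terms are bounded by $C\|h\|_q$ times
\begin{equation}\label{eq:comm}
\big(1+\|\nabla_z^2\ca\|_0+\|\cb\|_1+\|\cc\|_0\big)\|h\|_q+\|\nabla_z^2\ca\|_{q-2}\|h\|_2+\|\cb\|_q\|h\|_1+\|\cc\|_q\|h\|_0,
\end{equation}
where $\nabla_z^2\ca=(\partial^\iota\ca)_{|\iota|=2}$. The maximum principle gives \eqref{eq:lin}.

\subsubsection{The nonlinear equation}

{\it Step 1.- Local existence:} Choose $K_1$ such that $2/K_1\leq h_0\leq K_1/2$. Let $h^{(0)}=h_0$, and let $h^{(j+1)}$ solve the linear equation with datum $h_0$ and with the coefficients of $h^{(j)}$. By \eqref{eq:tame}, \eqref{eq:max} and \eqref{eq:lin} with $q=2$, there is $T>0$, depending only on $K_1$ and $\|h_0\|_2$, such that
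$$K_1^{-1}\leq h^{(j)}\leq K_1,\qquad\|h^{(j)}\|_2\leq2\|h_0\|_2$$
on $[0,T]$ for all $j$. For $q>2$, \eqref{eq:lin} then becomes
$$\|h^{(j+1)}_t\|_q^2\leq\|h_0\|_q^2+C_q\int_0^t\big(\|h^{(j+1)}_s\|_q^2+\|h^{(j)}_s\|_q^2\big)\,ds,$$
so every norm is bounded on $[0,T]$, uniformly in $j$. The maximum principle and \eqref{eq:tame} give
$$\|h^{(j+1)}_t-h^{(j)}_t\|_0\leq C\int_0^t\|h^{(j)}_s-h^{(j-1)}_s\|_0\,ds.$$
The sequence thus converges uniformly, and by interpolation in every norm $\|\cdot\|_q$, to a solution of \eqref{eq:h}. The equation shows that the time derivatives of $h$ grow at most polynomially in $v$, and that the mass of $f=hm_t$ is conserved. Hence $f$ is a regular solution with $p=1$, which proves ii).

\medskip

{\it Step 2.- Global existence:} Assume the hypotheses of iii) and fix $T>0$. By Step 1 it is enough to bound $1/h$ and $\|h\|_2$ on any interval of existence contained in $[0,T]$. The norms $\|\cb\|_0$ and $\|\cc\|_0$ are now bounded independently of $h$. So \eqref{eq:max} bounds $h$ above and below, and \eqref{eq:tame} holds with fixed constants.

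Let $\mathcal P_t$ be the semigroup generated by $a\Delta_v+\lambda v\cdot\nabla_v-v\cdot\nabla_x$. It satisfies
\begin{equation}\label{eq:grad}
\|\nabla_v\mathcal P_t\varphi\|_0\leq Ct^{-1/2}\|\varphi\|_0,\qquad0<t\leq T.
\end{equation}
On $\R^d$ this follows by differentiating its Gaussian kernel. On the sphere it is a case of the Kusuoka-Stroock gradient bound \cite{KS,Kus}: if $Y_0+\sum_{j\geq1}Y_j^2$ satisfies the parabolic H\"ormander condition on a compact manifold, then its semigroup satisfies $\|Y_j\mathcal P_t\varphi\|_0\leq Ct^{-1/2}\|\varphi\|_0$ for $j\geq1$ and bounded $t$. The condition holds here, because the first and second brackets of the rotation fields with $v\cdot\nabla_x$ span all directions in $x$.

Duhamel's formula and \eqref{eq:grad} give
$$\|\nabla_vh_t\|_0\leq C+C\int_0^t(t-s)^{-1/2}\big(1+\|\nabla_vh_s\|_0\big)\,ds,$$
so $\nabla_vh$ is bounded. Now differentiate \eqref{eq:h} once. As $\ca$ is constant, the resulting source terms are bounded by
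$$C\big(\|h\|_1+\|\cb\|_1\|\nabla_vh\|_0+\|\cc\|_1\|h\|_0\big)\leq C\|h\|_1.$$
Hence $\|h\|_1$ is bounded, by the maximum principle and Gronwall's lemma. For $q=2$ the expression \eqref{eq:comm} is then at most $C\|h\|_2$, so $\|h\|_2$ is bounded too. This proves iii) and completes the proof of Theorem \ref{thm:exist}. \qed

{\small
\begin{thebibliography}{99}

\bibitem{Ballerini} M. Ballerini et al., Interaction ruling animal collective behavior depends on topological rather than metric distance: evidence from a field study, \emph{Proc. Natl. Acad. Sci. USA} 105 (2008).

\bibitem{BCR} D. Benedetto, E. Caglioti, S. Rossi, Mean-field limit for particle systems with topological interactions, arXiv:2110.08099.

\bibitem{BD} A. Blanchet, P. Degond, Kinetic models for topological nearest-neighbor interactions, arXiv:1703.05131.

\bibitem{BCC} F. Bolley, J. A. Ca\~nizo, J. A. Carrillo, Stochastic mean-field limit: non-Lipschitz forces and swarming, \emph{Math. Models Methods Appl. Sci.} 21 (2011).

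\bibitem{BDM} M. Briant, A. Diez, S. Merino-Aceituno, Cauchy theory for general Vicsek models in collective dynamics and mean-field limit approximations, arXiv:2004.00883.

\bibitem{CWI} Y.-L. Chou, R. Wolfe, T. Ihle, Kinetic theory for systems of self-propelled particles with metric-free interactions, \emph{Phys. Rev. E} 86 (2012).

\bibitem{CS} F. Cucker, S. Smale, Emergent behavior in flocks, \emph{IEEE Trans. Automat. Control} 52 (2007).

\bibitem{DM} P. Degond, S. Motsch, Continuum limit of self-driven particles with orientation interaction, \emph{Math. Models Methods Appl. Sci.} 18 (2008).

\bibitem{DP} P. Degond, M. Pulvirenti, Propagation of chaos for topological interactions, arXiv:1803.01922.

\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{Diez} A. Diez, Propagation of chaos and moderate interaction for a piecewise deterministic system of geometrically enriched particles, arXiv:1908.00293.

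\bibitem{ES} G. L. Eyink, H. Spohn, Space-time invariant states of the ideal gas with finite number, energy, and entropy density, in \emph{On Dobrushin's Way}, Amer. Math. Soc., 2000.

\bibitem{FL} A. Frouvelle, J.-G. Liu, Dynamics in a kinetic model of oriented particles with phase transition, \emph{SIAM J. Math. Anal.} 44 (2012).

\bibitem{HZZ} Z. Hao, X. Zhang, X. Zhao, Quantitative propagation of chaos and fluctuations for kinetic McKean-Vlasov SDEs with singular interaction kernels, arXiv:2607.13379.

\bibitem{Ihle} T. Ihle, Kinetic theory of flocking: derivation of hydrodynamic equations, \emph{Phys. Rev. E} 83 (2011).

\bibitem{JW} P.-E. Jabin, Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, \emph{J. Funct. Anal.} 271 (2016).

\bibitem{Kal} O. Kallenberg, On the asymptotic behavior of line processes and systems of non-interacting particles, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

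\bibitem{KMT} T. K. Karper, A. Mellet, K. Trivisa, On strong local alignment in the kinetic Cucker-Smale model, in \emph{Hyperbolic Conservation Laws and Related Analysis with Applications}, Springer, 2014.

\bibitem{Kus} S. Kusuoka, Malliavin calculus revisited, \emph{J. Math. Sci. Univ. Tokyo} 10 (2003).

\bibitem{KS} S. Kusuoka, D. Stroock, Applications of the Malliavin calculus III, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34 (1987).

\bibitem{Lacker} D. Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, \emph{Probab. Math. Phys.} 4 (2023).

\bibitem{Lanford} O. E. Lanford, Time evolution of large classical systems, in Lecture Notes in Physics 38, Springer, 1975.

\bibitem{LP} G. Last, M. D. Penrose, Martingale representation for Poisson processes with applications to minimal variance hedging, \emph{Stochastic Process. Appl.} 121 (2011).

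\bibitem{LPbook} G. Last, M. D. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Oel} K. Oelschl\"ager, A law of large numbers for moderately interacting diffusion processes, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).

\bibitem{PY} M. D. Penrose, J. E. Yukich, Central limit theorems for some graphs in computational geometry, \emph{Ann. Appl. Probab.} 11 (2001).

\bibitem{Rez} F. Rezakhanlou, Boltzmann-Grad limits for stochastic hard sphere models, \emph{Comm. Math. Phys.} 248 (2004).

\bibitem{Stone} C. J. Stone, Consistent nonparametric regression, \emph{Ann. Statist.} 5 (1977).

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Szn} A.-S. Sznitman, Topics in propagation of chaos, in Lecture Notes in Math. 1464, Springer, 1991.

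\bibitem{Vicsek} T. Vicsek, A. Czir\'ok, E. Ben-Jacob, I. Cohen, O. Shochet, Novel type of phase transition in a system of self-driven particles, \emph{Phys. Rev. Lett.} 75 (1995).

\bibitem{WZH} J. Wang, M. Zhuang, H. Huang, The rigorous derivation of Vlasov equations with local alignments from moderately interacting particle systems, arXiv:2407.04387.

\bibitem{Wu} L. Wu, A new modified logarithmic Sobolev inequality for Poisson point processes and several applications, \emph{Probab. Theory Related Fields} 118 (2000).

\bibitem{Yates} C. A. Yates et al., Inherent noise can facilitate coherence in collective swarm motion, \emph{Proc. Natl. Acad. Sci. USA} 106 (2009).

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg-Landau models, \emph{Lett. Math. Phys.} 22 (1991).

\end{thebibliography}
}

\end{document}
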